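\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{example}{Example}
\newtheorem{remark}{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\Sp}{{\mathbb S}^{n-1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\av}[1]{\left\langle #1\right\rangle}
\newcommand{\En}{\mathcal E}
\DeclareMathOperator{\girth}{girth}

\begin{document}

\title{{\bf On the girth of normed spaces: a counterexample to Sch\"affer's conjecture}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The girth of a normed space is the infimum of the lengths of symmetric closed curves on its unit sphere. Sch\"affer conjectured that in dimension three, and hence in all higher dimensions, the girth is at most $2\pi$, with equality only for Euclidean spaces. We disprove both assertions. Arbitrarily close to the Euclidean norm of $\R^3$ there are real-analytic norms of girth greater than $2\pi$, and non-Euclidean ones of girth exactly $2\pi$. Their radial functions are finite products of radial functions of bodies of revolution with different axes. We also prove that in every dimension $n\ge5$ the conjecture holds, with its equality case, in a $C^2$-neighborhood of the Euclidean norm.
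\end{abstract}

\section{Introduction and Notation}

Let $X$ be a real normed space of dimension at least two, with unit sphere $S_X$. Lengths of curves in $X$ are measured with the norm of $X$. The {\em girth} of $X$ is
$$\girth(X)=2\inf\{\mathrm{length}(\gamma):\ \gamma\subset S_X\text{ joins some point } x \text{ to } -x\}.$$
Isometric spaces have the same girth, and the girth of a space does not exceed that of any of its subspaces. A space is {\em Euclidean} if its norm comes from an inner product, in which case its girth is $2\pi$.

The girth of a normed plane is the length of its unit circle, which by Go\l\k{a}b's theorem ranges over $[6,8]$ (see \cite{Th}). The general notion was introduced by Sch\"affer \cite{S1} and is a main subject of his book \cite{S2}. James and Sch\"affer \cite{JS} proved that a Banach space is super-reflexive exactly when its girth exceeds $4$. Sch\"affer's conjecture that a space and its dual have the same girth was proved by \'Alvarez Paiva \cite{AP1} and extended by Faifman \cite{Fa}.

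Another conjecture of Sch\"affer concerns the largest value of the girth (see \cite{S2} and the problem list \cite{AP2}):
\begin{quote}
{\em The girth of a three-dimensional normed space is at most $2\pi$, and it equals $2\pi$ only if the space is Euclidean.}
\end{quote}
By passing to subspaces, this would give the same statement in every dimension $n\ge3$. Dvoretzky's theorem (see \cite{KM} for recent bounds) implies that the largest girth in dimension $n$ tends to $2\pi$ as $n\to\infty$. In dimension three, Ivanov's Finsler version of Pu's inequality \cite{Iv} bounds $\girth(X)^2/\pi$ by the Holmes--Thompson area of $S_X$. However, this area can exceed $4\pi$. The conjectured inequality is immediate when the unit ball is a body of revolution, since its equator has length $2\pi$. To our knowledge, both parts of the conjecture have remained open. In this paper we show that both are false.

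Our construction uses bodies of revolution, which also appear in the work of Alfonseca and Kim \cite{AK} on intersection bodies. They describe a body of revolution by a function of one variable, express the volume of an inclined central section as an Abel-type integral of that function, and analyze this integral to second order near the equator. We also use a function of one variable, but study the length of the shortest symmetric curve near a central section. A single body of revolution cannot be a counterexample, because of its equator. But the contributions of rapidly oscillating profiles that are flat at their equators turn out to be additive, so that different axes can be combined.

Two ideas come from earlier work. Adding oscillations one at a time, to produce a prescribed quadratic effect, goes back to Nash \cite{Na}. Studying perturbations of the round metric by averaging along great circles is classical; see Guillemin \cite{Gu} and, for systolic questions, \'Alvarez Paiva and Balacheff \cite{AB}. In our problem the first-order average vanishes on every great circle, and the second order decides.

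Throughout, $n\ge3$, and $|x|$ and $x\cdot y$ denote the Euclidean norm and inner product. An even function $\phi\in C^2(\Sp)$ is always extended to $\R^n\setminus\{0\}$ as a homogeneous function of degree zero. If $\|\phi\|_{C^2}$ is small, then
$$\|x\|_\phi=|x|\,e^{\phi(x)}$$
is a norm whose square has positive definite Hessian away from the origin. Its unit ball has radial function $e^{-\phi}$. We write $X_\phi=(\R^n,\|\cdot\|_\phi)$. Spheres and Grassmannians carry their invariant probability measures. The standard facts about spherical harmonics that we use can be found in \cite{Gr}.

In Section 2 we compute the girth of $X_\phi$ to second order in $\phi$. In Section 3 we evaluate the resulting quadratic form on bodies of revolution and construct the counterexamples (Theorem \ref{thm:main}). In Section 4 we prove that for $n\ge5$ every non-Euclidean norm that is $C^2$-close to the Euclidean one has girth less than $2\pi$ (Theorem \ref{thm:local}).

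\section{The second variation of the girth}

For a $2\pi$-periodic function $h$ we put
$$\av{h}=\frac1{2\pi}\int_0^{2\pi}h(t)\,dt,\qquad \hat h_m=\av{h(t)e^{-imt}},\qquad \tilde h(t)=h(t+\pi/2).$$
Let $E\subset\R^n$ be a two-dimensional subspace with orthonormal basis $v_1,v_2$, and let $v(t)=v_1\cos t+v_2\sin t$. To an even function $\phi$ we associate
$$f(t)=\phi(v(t)),\qquad g(t)=P_{E^\perp}\nabla\phi(v(t)),$$
where $P_{E^\perp}$ is the orthogonal projection. Then $f$ has only even frequencies and $g$ has only odd ones. Since $v'=\tilde v$ and $v''=-v$,
\begin{equation}\label{eq:grad}
\nabla\phi(v)=f'v'+g,\qquad \phi(v')=\tilde f,\qquad \nabla\phi(v')=-\tilde f'v+\tilde g.
\end{equation}

\begin{definition}
For an odd integer $m$, let $\chi_m=\sin(m\pi/2)\in\{-1,1\}$ and $w_m=(m-\chi_m)/(m+\chi_m)$. We define
\begin{align}
A_\phi(E)&=\av{\tfrac12(\tilde f-f)^2+f'\tilde f'+\tfrac12f'^2},\notag\\
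Q_\phi(E)&=A_\phi(E)-\frac12\sum_{m\text{ odd}}w_m|\hat g_m|^2,\label{eq:Q}\\
\En_\phi(E)&=\av{f^2+f'^2+|g|^2}.\notag
\end{align}
\end{definition}

These quantities are quadratic in $\phi$, continuous in $E$, and independent of the basis of $E$. Note that $w_{\pm1}=0$, $w_{\pm3}=2$, $0\le w_m\le2$, and $w_m\to1$ as $|m|\to\infty$.

We begin with the length of a symmetric curve that stays close to $E$.

\begin{lemma}\label{lem:length}
Let $z:\R\to E^\perp$ be a $C^1$ function with $z(t+\pi)=-z(t)$, and suppose that $\delta=\|\phi\|_{C^2}+\|z\|_{C^1}$ is sufficiently small. Then the length $L$ in $X_\phi$ of the curve $\gamma=(v+z)/\|v+z\|_\phi$, $0\le t\le2\pi$, satisfies
$$\frac{L}{2\pi}=1+A_\phi(E)+J(z)+O(\delta)\Big(\En_\phi(E)+\av{|z|^2+|z'|^2}\Big),$$
where
$$J(z)=\av{\tfrac12\big(|z'|^2-|z|^2\big)+z'\cdot\tilde g-z\cdot g}.$$
The implied constant depends only on $n$.
\end{lemma}

\begin{proof}
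Put $\omega=(v+z)/|v+z|$, $b=(\phi\circ\omega)'$ and $y=\omega'-b\omega$. Then $\gamma=e^{-\phi(\omega)}\omega$ and $\gamma'=e^{-\phi(\omega)}y$, so
\begin{equation}\label{eq:speed}
\|\gamma'\|_\phi=|y|\exp\big(\phi(y)-\phi(\omega)\big).
\end{equation}
Let $\eta=\eta(t)$ be the sum of the absolute values of $z,z',f,f',g,\tilde f,\tilde f',\tilde g$ at $t$. Thus $\eta=O(\delta)$. Since $|v+z|^2=1+|z|^2$, we have $\omega=v+z+O(\eta^2)$, $\omega'=v'+z'+O(\eta^2)$, and
$$|\omega'|^2=\frac{1+|z'|^2}{1+|z|^2}-\frac{(z\cdot z')^2}{(1+|z|^2)^2}=1+|z'|^2-|z|^2+O(\eta^4).$$
Also $\nabla\phi(\omega)=\nabla\phi(v)+O(\delta\eta)$, which gives $b=f'+O(\delta\eta)$. Using $|y|^2=|\omega'|^2+b^2$, we obtain
$$y=v'+z'-f'v+O(\delta\eta),\qquad |y|=1+\tfrac12\big(|z'|^2-|z|^2+f'^2\big)+O(\delta\eta^2).$$
The gradients in \eqref{eq:grad} are $O(\eta)$, and the Hessian of $\phi$ is $O(\delta)$ near the sphere. Taylor's formula at $v$ and at $v'$ therefore yields
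$$\phi(\omega)=f+z\cdot g+O(\delta\eta^2),\qquad \phi(y)=\tilde f+f'\tilde f'+z'\cdot\tilde g+O(\delta\eta^2).$$
Substituting in \eqref{eq:speed},
$$\|\gamma'\|_\phi=1+(\tilde f-f)+\tfrac12(\tilde f-f)^2+f'\tilde f'+z'\cdot\tilde g-z\cdot g+\tfrac12\big(|z'|^2-|z|^2+f'^2\big)+O(\delta\eta^2).$$
It remains to average in $t$, noting that $\langle\tilde f-f\rangle=0$.
\end{proof}

The form $Q_\phi$ appears when the displacement $z$ is chosen optimally.

\begin{lemma}\label{lem:upper}
For every $C^1$ function $z:\R\to E^\perp$ with $z(t+\pi)=-z(t)$ we have $A_\phi(E)+J(z)\ge Q_\phi(E)$. Moreover, if $\|\phi\|_{C^2}$ is sufficiently small, then for every $E$
\begin{equation}\label{eq:upper}
\frac{\girth(X_\phi)}{2\pi}\le1+Q_\phi(E)+C_n\|\phi\|_{C^2}\,\En_\phi(E).
\end{equation}
\end{lemma}

\begin{proof}
For odd $m$, the $m$-th Fourier coefficient of $\tilde g$ is $i^m\hat g_m=i\chi_m\hat g_m$. By Parseval's identity,
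$$J(z)=\sum_{m\text{ odd}}\Big[\tfrac12(m^2-1)|\hat z_m|^2+(m\chi_m-1)\,\mathrm{Re}\big(\overline{\hat z_m}\cdot\hat g_m\big)\Big].$$
Since $m^2-1=(m\chi_m-1)(m\chi_m+1)$, completing the square gives
$$J(z)=\frac12\sum_{m\text{ odd}}(m^2-1)\Big|\hat z_m+\frac{\hat g_m}{m\chi_m+1}\Big|^2-\frac12\sum_{m\text{ odd}}w_m|\hat g_m|^2.$$
This proves the first claim, with equality for the real function $z$ given by $\hat z_m=-\hat g_m/(m\chi_m+1)$. For this function,
$$\|z\|_{C^1}\le C\sum_{m\text{ odd}}|\hat g_m|\le C'\av{|g'|^2}^{1/2}=O(\|\phi\|_{C^2}),\qquad \av{|z|^2+|z'|^2}\le C\av{|g|^2}.$$
The corresponding curve satisfies $\gamma(t+\pi)=-\gamma(t)$, so \eqref{eq:upper} follows from Lemma \ref{lem:length}.
\end{proof}

For a lower bound we must check that a shortest curve is of the kind just considered.

\begin{lemma}\label{lem:second}
Fix an even function $\phi\in C^\infty(\Sp)$. As $\eps\to0^+$,
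$$\frac{\girth(X_{\eps\phi})}{2\pi}=1+\eps^2\min_EQ_\phi(E)+O(\eps^3),$$
where the implied constant may depend on $\phi$.
\end{lemma}

\begin{proof}
The upper bound is contained in \eqref{eq:upper}. For the lower bound, identify the unit sphere of $X_{\eps\phi}$ with $\Sp$ by radial projection. Lengths are then given by the Finsler metric
$$F_\eps(\omega,\xi)=e^{-\eps\phi(\omega)}\big\|\xi-\eps(\nabla\phi(\omega)\cdot\xi)\,\omega\big\|_{\eps\phi},\qquad \xi\perp\omega.$$
It is smooth in $(\eps,\omega,\xi)$ for $\xi\ne0$, strongly convex for small $\eps$, and invariant under the antipodal map. Also, $F_0$ is the round metric.

Half of the girth is the least length $\ell$ of a non-contractible loop for the induced metric on projective space. Since $F_\eps/F_0=1+O(\eps)$, we have $\ell=\pi+O(\eps)$. A shortest loop exists by compactness. It minimizes length near each of its points, so it is a smooth closed geodesic. Its lift is a unit-speed $F_\eps$-geodesic $\omega:\R\to\Sp$ with $\omega(s+\ell)=-\omega(s)$.

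The geodesic equation depends smoothly on $\eps$. Hence, on $[0,2\pi]$, the curve $\omega(s)$ is within $O(\eps)$ in $C^1$ of the great circle $v(s)$ with the same initial point and direction. Let $E$ be the plane of this circle, and let $t(s)$ be the polar angle of the projection of $\omega(s)$ onto $E$. Then $t'(s)=1+O(\eps)$. The difference $t(s+\ell)-t(s)$ is an odd multiple of $\pi$ and is close to $\pi$, so it equals $\pi$.

Using $t$ as the parameter, we see that $\omega$ is the radial projection of $v(t)+z(t)$, where $z(t)\in E^\perp$, $z(t+\pi)=-z(t)$ and $\|z\|_{C^1}=O(\eps)$. Lemmas \ref{lem:length} and \ref{lem:upper}, applied to $\eps\phi$, give $\ell/\pi\ge1+\eps^2Q_\phi(E)-O(\eps^3)$.
\end{proof}

\begin{example}
Suppose that $\phi$ agrees on the sphere with a homogeneous polynomial $p$ of degree four. Then $f$ has frequencies $0,\pm2,\pm4$, and $g=P_{E^\perp}\nabla p(v)$ has frequencies $\pm1,\pm3$. The coefficient of $|\hat f_m|^2$ in $A_\phi$ is $3m^2/2$ if $m\equiv0\pmod 4$, and $2-m^2/2$ if $m\equiv2\pmod4$. Therefore
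\begin{equation}\label{eq:quartic}
Q_\phi(E)=48|\hat f_4|^2-2|\hat g_3|^2.
\end{equation}
\end{example}

\section{Bodies of revolution and the counterexample in dimension three}

In this section $n=3$, and we write $Q_\phi(u)$ for $Q_\phi(u^\perp)$, $u\in\mathbb S^2$. By Lemma \ref{lem:second}, our task is to find $\phi$ such that $Q_\phi$ is positive everywhere.

The unit ball of $X_\phi$ is a body of revolution about the unit vector $a$ when $\phi(x)=\psi(x\cdot a)$ on $\mathbb S^2$, for an even function $\psi$ that we call the {\em profile}. Let $\theta$ be the angle between $u$ and $a$, and choose the basis of $u^\perp$ so that $a=v_1\sin\theta+u\cos\theta$. Identifying $g$ with the scalar $g\cdot u$, we have
\begin{equation}\label{eq:profile}
f(t)=\psi(\sin\theta\cos t),\qquad g(t)=\cos\theta\;\psi'(\sin\theta\cos t).
\end{equation}
In particular, the normalized spherical Radon transform of $\phi$ is
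\begin{equation}\label{eq:abel}
\mathcal R\phi(u)=\av f=\frac2\pi\int_0^{\sin\theta}\frac{\psi(s)\,ds}{\sqrt{\sin^2\theta-s^2}},\qquad 0<\theta<\pi,
\end{equation}
which is the three-dimensional case of the transform studied in \cite{AK}.

Our first profile makes $Q_\phi$ positive on average.

\begin{lemma}\label{lem:seed}
For $\phi_0(x)=(x\cdot a)^4$, $x\in\mathbb S^2$, we have
$$Q_{\phi_0}(u)=\frac{11}{16}\sin^8\theta-\frac12\sin^6\theta,\qquad \int_{\mathbb S^2}Q_{\phi_0}(u)\,du=\frac{16}{315}.$$
\end{lemma}

\begin{proof}
By \eqref{eq:profile}, $\hat f_4=\frac1{16}\sin^4\theta$ and $\hat g_3=\frac12\cos\theta\sin^3\theta$. So \eqref{eq:quartic} gives $Q_{\phi_0}=\frac3{16}\sin^8\theta-\frac12\sin^6\theta\cos^2\theta$, which is the first formula. The means of $\sin^8\theta$ and $\sin^6\theta$ over $\mathbb S^2$ are $128/315$ and $16/35$, and the second formula follows.
\end{proof}

Observe that $Q_{\phi_0}$ is negative for small $\theta>0$, that is, on sections close to the equator. We will correct this with the oscillating profiles
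$$\psi_\lambda(s)=\lambda^{-1}s^4\cos(\lambda s),\qquad \phi_{a,\lambda}(x)=\psi_\lambda(x\cdot a)\quad(x\in\mathbb S^2).$$
The next lemma shows that their effect does not depend on the function to which they are added.

\begin{lemma}\label{lem:osc}
Let $\phi\in C^\infty(\mathbb S^2)$ be even, let $a\in\mathbb S^2$ and $b\in\R$. As $\lambda\to\infty$,
$$Q_{\phi+b\phi_{a,\lambda}}\longrightarrow Q_\phi+b^2q_a\quad\text{uniformly on }\mathbb S^2,$$
where
$$q_a(u)=\frac7{1024}\big(11\sin^{10}\theta-10\sin^8\theta\big).$$
\end{lemma}

\begin{proof}
By compactness, it suffices to prove convergence along sequences $\lambda_k\to\infty$ and $u_k\to u$ for which the bases of $u_k^\perp$ chosen above also converge. Let $f_k,g_k$ be the functions associated with $\phi_{a,\lambda_k}$ and $u_k^\perp$. Put $\sigma_k=\sin\theta_k$, $\sigma=\sin\theta$ and $\Lambda_k=\lambda_k\sigma_k$. By \eqref{eq:profile}, $f_k=O(1/\lambda_k)$ and
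\begin{align*}
f_k'(t)&=\sigma_k^5\,\sin t\,\cos^4t\,\sin(\Lambda_k\cos t)+O(1/\lambda_k),\\
g_k(t)&=-\sigma_k^4\cos\theta_k\,\cos^4t\,\sin(\Lambda_k\cos t)+O(1/\lambda_k).
\end{align*}
If $\sigma=0$, then $f_k,f_k',g_k$ tend to zero uniformly and $q_a(u)=0$, so the claim holds.

Now let $\sigma>0$, so that $\Lambda_k\to\infty$. After the substitution $s=\cos(t-t_0)$, the Riemann--Lebesgue lemma shows that
\begin{equation}\label{eq:RL}
\lim_{\Lambda\to\pm\infty}\av{h(t)e^{i\Lambda\cos(t-t_0)}}=0\qquad\text{for all }h\in L^1,\ t_0\in\R.
\end{equation}
Thus $f_k'$ and $g_k$ tend to zero weakly in $L^2$. The corresponding functions for $\phi$ converge strongly, and the weights $w_m$ are bounded. Hence all mixed terms in \eqref{eq:Q} tend to zero, and it remains to find the limit of $Q_{\phi_{a,\lambda_k}}(u_k)$.

The product $\sin(\Lambda\cos t)\sin(\Lambda\sin t)$ is a linear combination of the two functions $\cos(\sqrt2\Lambda\cos(t\pm\pi/4))$. So $\langle f_k'\tilde f_k'\rangle\to0$ by \eqref{eq:RL}. From $2\sin^2x=1-\cos2x$ and \eqref{eq:RL} we also get
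\begin{align*}
\av{f_k'^2}&\to\tfrac12\sigma^{10}\av{\sin^2t\cos^8t}=\tfrac7{512}\sigma^{10},\\
\av{g_k^2}&\to\tfrac12\sigma^8(1-\sigma^2)\av{\cos^8t}=\tfrac{35}{256}\sigma^8(1-\sigma^2).
\end{align*}
Finally, $w_m-1\to0$, so this sequence defines a compact Fourier multiplier on $L^2$. Since $g_k\to0$ weakly, $\sum_m(w_m-1)|(\widehat{g_k})_m|^2\to0$. The required limit is therefore
$$\tfrac7{1024}\sigma^{10}-\tfrac{35}{512}\sigma^8(1-\sigma^2)=q_a(u).\qedhere$$
\end{proof}

Only non-negative multiples of $q_a$ can be added in this way. As the axis is free, this is no restriction.

\begin{lemma}\label{lem:cone}
Let $V$ be the space of restrictions to $\mathbb S^2$ of even polynomials of degree at most $10$ with mean zero. Every element of $V$ is a finite linear combination of the functions $q_a$, $a\in\mathbb S^2$, with non-negative coefficients.
\end{lemma}

\begin{proof}
Let $p_a(x)=(x\cdot a)^{10}$. By \eqref{eq:abel}, $\mathcal Rp_a=\frac{63}{256}\sin^{10}\theta$. The spherical Laplacian satisfies $\Delta\sin^{10}\theta=100\sin^8\theta-110\sin^{10}\theta$. Hence
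$$q_a=-\tfrac1{360}\,\Delta\mathcal Rp_a.$$
The powers $p_a$ span all homogeneous polynomials of degree $10$. On the sphere, these form the sum of the spaces of harmonics of degrees $0,2,\dots,10$. The transform $\mathcal R$ acts on each of these spaces as a non-zero scalar, and $\Delta$ maps their sum onto $V$. So the functions $q_a$ belong to $V$ and span it.

Moreover, $q_a(u)=q_u(a)$, and therefore $\int q_a\,da=0$. If $T$ is a non-zero linear functional on $V$, then the continuous function $a\mapsto T(q_a)$ has mean zero and does not vanish identically, so it takes both signs. By the separation theorem, the origin is an interior point of the convex hull of $\{q_a\}$ in $V$. The lemma follows by scaling.
\end{proof}

We can now prove our main result.

\begin{theorem}\label{thm:main}
There is an even real-analytic function $\phi$ on $\mathbb S^2$ such that the three-dimensional normed spaces $X_{\eps\phi}$ satisfy
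$$\girth(X_{\eps\phi})\ge2\pi\Big(1+\frac{\eps^2}{20}\Big)$$
for all sufficiently small $\eps>0$. Furthermore, every $C^\infty$-neighborhood of the Euclidean norm of $\R^3$ contains a non-Euclidean norm, real-analytic away from the origin, whose girth is exactly $2\pi$.
\end{theorem}

\begin{proof}
Let $\phi_0$ be the function of Lemma \ref{lem:seed}, with any axis $a_0$. Then $\frac{16}{315}-Q_{\phi_0}\in V$. By Lemma \ref{lem:cone} there are $a_1,\dots,a_N\in\mathbb S^2$ and $b_1,\dots,b_N\in\R$ such that
$$Q_{\phi_0}+\sum_{j=1}^Nb_j^2q_{a_j}\equiv\frac{16}{315}>\frac1{20}.$$
Apply Lemma \ref{lem:osc} $N$ times, choosing each $\lambda_j$ sufficiently large after $\lambda_1,\dots,\lambda_{j-1}$ have been fixed. We obtain a function
$$\phi(x)=(x\cdot a_0)^4+\sum_{j=1}^N\frac{b_j}{\lambda_j}\,(x\cdot a_j)^4\cos(\lambda_j\,x\cdot a_j),\qquad x\in\mathbb S^2,$$
with $\min Q_\phi>1/20$ and $\|\phi-\phi_0\|_\infty<1/32$. With $\phi$ now fixed, Lemma \ref{lem:second} gives the first assertion.

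For the second, put $\phi_s=\phi_0+s(\phi-\phi_0)$ for $0\le s\le1$, and let $\eps$ be small. The girth of $X_{\eps\phi_s}$ is continuous in $s$, because the corresponding Finsler metrics vary continuously, uniformly on unit tangent vectors. It exceeds $2\pi$ at $s=1$. It is less than $2\pi$ at $s=0$, by Lemma \ref{lem:second} and the inequality $\min Q_{\phi_0}<0$. So it equals $2\pi$ for some $s$.

None of these spaces is Euclidean. Indeed, on a great circle through $a_0$, the fourth Fourier coefficient of $\phi_s$ has modulus at least $1/16-1/32$. Hence that of $e^{2\eps\phi_s}=1+2\eps\phi_s+O(\eps^2)$ is non-zero for all $s$ once $\eps$ is small, and $\|\cdot\|_{\eps\phi_s}^2$ is not a quadratic form. Finally, $\eps\phi_s\to0$ in $C^\infty$ as $\eps\to0$, uniformly in $s$.
\end{proof}

\begin{remark}
It matters in Lemma \ref{lem:osc} that the amplitude $s^4$ vanishes at the equator. For the profile $\lambda^{-1}\cos(\lambda s)$, the form $Q$ is zero at $\theta=0$, while for $0<\theta<\pi$ it converges to $\frac18\sin^2\theta-\frac14\cos^2\theta$. This convergence is not uniform.
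\end{remark}

\begin{remark}
There are also counterexamples whose unit ball is a polytope. By the Arzel\`a--Ascoli theorem and the lower semicontinuity of length, the girth is lower semicontinuous under Hausdorff convergence of unit balls. Thus every symmetric convex body close enough to the unit ball of $X_{\eps\phi}$ defines a space of girth greater than $2\pi$.
\end{remark}

\section{Local maximality of the Euclidean norm in dimensions five and higher}

We return to arbitrary $n\ge3$ and compute the mean of $Q_\phi$ over all planes. Let $P_k$ be the Legendre polynomial of degree $k$ for $\Sp$, normalized by $P_k(1)=1$. For even $k$, the eigenvalues of $-\Delta$ and of $\mathcal R$ on harmonics of degree $k$ are
$$\mu_k=k(k+n-2),\qquad r_k=P_k(0)=(-1)^{k/2}\frac{1\cdot3\cdots(k-1)}{(n-1)(n+1)\cdots(n+k-3)}.$$
Note that $\int\En_\phi(E)\,dE=\|\phi\|_2^2+\|\nabla\phi\|_2^2=\|\phi\|_{H^1}^2$. Also, by \eqref{eq:Q} and the Cauchy--Schwarz inequality,
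\begin{equation}\label{eq:cont}
\int|Q_\phi(E)-Q_h(E)|\,dE\le C\,\|\phi-h\|_{H^1}\|\phi+h\|_{H^1}
\end{equation}
for all even $\phi,h\in C^2(\Sp)$.

\begin{lemma}\label{lem:mean}
Let $\phi\in C^2(\Sp)$ be even, with expansion $\sum_kY_k$ in spherical harmonics. Then
$$\int Q_\phi(E)\,dE=\sum_kc_k\|Y_k\|_2^2,\qquad c_k=(n-1)(1-r_k)+\mu_k\Big(r_k-\frac{n-3}{2(n-1)}\Big).$$
If $n\ge5$, then $c_4\le0$, and there is $\kappa_n>0$ such that $c_k\le-\kappa_n\mu_k$ for all even $k\ge6$.
\end{lemma}

\begin{proof}
The left side is a rotation-invariant quadratic form, continuous in $H^1$. By Schur's lemma it has the stated diagonal form for some numbers $c_k$. We find $c_k$ by averaging $Q_\phi(E)$ as $\phi$ runs through an orthonormal basis of the harmonics of degree $k$.

By the addition formula, the average of $\phi(x)\phi(y)$ is $P_k(x\cdot y/|x||y|)$. Differentiating once in $x$ and once in $y$ along directions in $E^\perp$, we see that the averages of $f(t)f(t+s)$ and of $g(t)\cdot g(t+s)$ are, respectively,
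$$F(s)=P_k(\cos s),\qquad G(s)=(n-2)P_k'(\cos s).$$
In particular, the average of $|\hat g_m|^2$ is $\hat G_m$. The equation $F''+(n-2)\cot s\,F'+\mu_kF=0$ gives $F''(\pi/2)=-\mu_kr_k$ and $-F''(0)=P_k'(1)=\mu_k/(n-1)$. So the average of $A_\phi(E)$ is
\begin{equation}\label{eq:meanA}
F(0)-F(\pi/2)-F''(\pi/2)-\tfrac12F''(0)=1-r_k+\mu_kr_k+\frac{\mu_k}{2(n-1)}.
\end{equation}
Next, the identity $G(s)\sin s=-(n-2)F'(s)$ gives $\hat G_{j-1}-\hat G_{j+1}=2(n-2)j\hat F_j$. Split the odd integers into pairs $j\pm1$ with $j\equiv2\pmod4$. For such $j$ we have $w_{j\pm1}=1\pm2/j$, and the sum of the corresponding $\hat F_j$ is $(F(0)-F(\pi/2))/2$. Therefore
\begin{equation}\label{eq:meanG}
\sum_{m\text{ odd}}w_m\hat G_m=G(0)-4(n-2)\sum_{j\equiv2\ (4)}\hat F_j=(n-2)\Big(\frac{\mu_k}{n-1}-2(1-r_k)\Big).
\end{equation}
Subtracting half of \eqref{eq:meanG} from \eqref{eq:meanA} gives the formula for $c_k$. In particular,
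\begin{equation}\label{eq:c4}
c_4=-\frac{(n+2)(n+4)(n-5)}{n^2-1}.
\end{equation}
Finally, write
$$\frac{c_k}{\mu_k}=1-\frac{n-3}{2(n-1)}-\Big(1-\frac{n-1}{\mu_k}\Big)(1-r_k).$$
For $k\ge6$ we have $r_k\le r_4<1$ and $\mu_k\ge\mu_6>\mu_4>n-1$. Hence $c_k/\mu_k\le c_4/\mu_4-\kappa_n$, where $\kappa_n=(n-1)(\mu_4^{-1}-\mu_6^{-1})(1-r_4)>0$.
\end{proof}

Since $c_4=0$ when $n=5$, we need a separate argument for quartics.

\begin{lemma}\label{lem:quartic}
If $h$ is a non-zero spherical harmonic of degree four, then $Q_h(E)<0$ for some $E$.
\end{lemma}

\begin{proof}
Let $p$ be the homogeneous harmonic polynomial that extends $h$, and suppose that $Q_h\ge0$ everywhere. With $\zeta=v_1-iv_2$ we have $v(t)=\frac12(\zeta e^{it}+\bar\zeta e^{-it})$. Thus $\hat f_4=p(\zeta)/16$ and $\hat g_3=P_{E^\perp}\nabla p(\zeta)/8$, and \eqref{eq:quartic} gives
$$|P_{E^\perp}\nabla p(\zeta)|\le\sqrt6\,|p(\zeta)|.$$
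Along a smooth path of orthonormal pairs $(v_1,v_2)$ we have $\zeta'=i\alpha\zeta+\nu$, where $\alpha$ is real and $\nu$ lies in the complexification of $E^\perp$. By Euler's identity,
$$|(p(\zeta))'|\le\big(4|\alpha|+\sqrt6\,|\nu|\big)\,|p(\zeta)|.$$
The set of orthonormal pairs is connected for $n\ge3$. So, by Gronwall's inequality, $p(\zeta)$ vanishes for all pairs if it vanishes for one.

The non-zero points of the complex cone $\sum x_j^2=0$ are exactly the positive multiples of the vectors $\zeta$. As $n\ge3$, this cone meets $\{p=0\}$ outside the origin. Hence $p$ vanishes on the whole cone, and is divisible by the irreducible polynomial $\sum x_j^2$. This is impossible for a non-zero harmonic polynomial.
\end{proof}

\begin{theorem}\label{thm:local}
For every $n\ge5$ there is $\delta_n>0$ with the following property. If $\phi\in C^2(\Sp)$ is even and $\|\phi\|_{C^2}<\delta_n$, then $\girth(X_\phi)\le2\pi$, with equality if and only if $X_\phi$ is Euclidean.
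\end{theorem}

\begin{proof}
If not, there are functions $\phi_j\to0$ in $C^2$ such that each $X_{\phi_j}$ is non-Euclidean and has girth at least $2\pi$.

We first choose a position. For a small symmetric matrix $B$, the norm $x\mapsto\|x+Bx\|_\phi$ defines a space isometric to $X_\phi$. It corresponds to the function
$$\phi^B(x)=\log|x+Bx|+\phi(x+Bx),\qquad x\in\Sp,$$
which satisfies $\|\phi^B\|_{C^2}=O(\|B\|+\|\phi\|_{C^2})$. Consider the projection of $\phi^B$ onto the harmonics of degrees $0$ and $2$. Its derivative in $B$ at $(B,\phi)=(0,0)$ is the isomorphism $B\mapsto Bx\cdot x$. By the implicit function theorem, this projection vanishes for some $B=B(\phi)$ that tends to zero with $\phi$. We may therefore assume that $\phi_j$ has no components of degrees $0$ and $2$. It is non-zero, since $X_{\phi_j}$ is not Euclidean.

Put $h_j=\phi_j/\|\phi_j\|_{H^1}$. By \eqref{eq:upper},
\begin{equation}\label{eq:almost}
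Q_{h_j}(E)\ge-C_n\|\phi_j\|_{C^2}\,\En_{h_j}(E)\qquad\text{for every }E,
\end{equation}
and the right side tends to zero in $L^1$. Integrating and using Lemma \ref{lem:mean}, we find that the part of $h_j$ of degree at least $6$ tends to zero in $H^1$. Hence a subsequence of $(h_j)$ converges in $H^1$ to a harmonic $h$ of degree four with $\|h\|_{H^1}=1$. By \eqref{eq:cont} and \eqref{eq:almost}, $Q_h\ge0$ almost everywhere, and so everywhere by continuity. This contradicts Lemma \ref{lem:quartic}.
\end{proof}

\begin{remark}
Lemma \ref{lem:mean} explains the role of dimension three. The construction in Section 3 uses a low frequency for which $Q$ has positive mean, and high frequencies that redistribute $Q$ without changing its mean in the limit. By \eqref{eq:c4}, the first ingredient is available for $n=3$ and $n=4$. Since $c_k/\mu_k\to-(n-3)/(2n-2)$, the second is available only for $n=3$. We have not decided whether the Euclidean norm is a local maximum of the girth in $\R^4$, nor whether it is the global maximum in any dimension $n\ge4$.
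\end{remark}

\end{document}
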